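# Huygens' principle in four dimensions: new wave operators and a classification theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hadamard asked which wave operators have Green's functions without a tail. In four dimensions the known nontrivial examples are Günther's plane waves and a family on products of two surfaces of constant curvature. We construct new examples that depend on an arbitrary holomorphic function of two complex variables. We also prove a converse: apart from Petrov type D, our construction gives every Huygens operator that has a light ray whose Jacobi curve is not algebraic of bounded degree. Under the same hypothesis, with no restriction on the Petrov type, every self-adjoint Huygens operator is a plane wave operator.

## 1. Introduction

Let $P=\Box_g+V+c$ be a scalar operator with smooth real coefficients on a four-manifold $M$. Here $g$ has signature $(-,+,+,+)$, $V$ is a vector field and $c$ is a function. All statements are local. Two operators are *equivalent* if they are related by a change of coordinates and $P\mapsto\lambda P\mu$, with $\lambda,\mu$ nowhere vanishing functions.

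Ronge [R] recovers Hadamard coefficients from Green's operators. He observes that, in dimension four, the expansion of a single Green's operator determines only the coefficients $V^0$ and $V^1$ on the diagonal. On the light cone, $V^1$ is a constant multiple of the boundary value of the *tail*, the part of the Green's function inside the cone. How much geometry does this coefficient see?

The extreme form of this question is Hadamard's problem [H]: find, up to equivalence, all *Huygens operators*, those whose tail vanishes. For these, the action-like function of [R] equals its Minkowski value along every unit-speed timelike geodesic.

### Previous results

- On conformally flat spaces the only Huygens operator is the ordinary wave operator (Mathisson [Ma]).
- The wave operators of plane waves are Huygens (Günther [G1]). Plane waves are the only nonflat Ricci-flat examples (McLenaghan [Mc]).
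- **(N)** A Huygens operator on a spacetime of Petrov type N is equivalent to the wave operator of a plane wave [CM1, MW].
- **(D)** There is no formally self-adjoint Huygens operator on a spacetime of Petrov type D [CM2, Wü].
- There is no Huygens operator on a spacetime of Petrov type III [CMS].
- Czapor and McLenaghan [CzM] found non-self-adjoint examples on products of two surfaces of constant curvature. To my knowledge these are the only nontrivial examples found since [G1].

Carminati and McLenaghan conjectured that every formally self-adjoint Huygens operator comes from a plane wave or from flat space [CM1, CMS]. Petrov types I and II have remained open.

### The new operators

Let $\mathcal S$ be the six-dimensional space of real quadratic forms on $\mathbb R^3$. Call a smooth map $\Phi:M\to\mathcal S$ *admissible* if for each $x$ there is a non-real point $[p]\in\mathbb{CP}^2$ such that $d\Phi(T_xM)$ is the space of forms vanishing at $p$.

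**Theorem A.** *Let $\Phi$ be admissible. There is a second-order operator $P_\Phi$, unique up to a factor, that annihilates the functions $x\mapsto f(\Phi_x(q))$ for all $q\in\mathbb R^3$ and $f\in C^\infty(\mathbb R)$. It is normally hyperbolic and Huygens.*

There are three basic examples.

**(a)** Let $\Phi=vq_0^2+2q_0(y_1q_1+y_2q_2)+L(u)(q_1,q_2)$, with $dL/du$ definite. Then $P_\Phi=(dL/du)^{ij}\partial_{y_i}\partial_{y_j}-4\partial_u\partial_v$. These are Günther's operators.

**(b)** Let $A(u)$ be any smooth curve of positive definite $3\times3$ matrices, and let $dL/du=A$. On $\mathbb R\times(\mathbb R^3\setminus0)$ put $\Phi=L(u)(q)+(x\cdot q)^2$. This is admissible, with $p$ given by $x\cdot p=A(u)(p)=0$. Direct differentiation gives
$$P_\Phi=\sum_{a,b}A^{ab}(u)\,\partial_{x_a}\partial_{x_b}-2\,(x\cdot\partial_x+1)\,\partial_u. \tag{1}$$

**(c)** Let $\Theta$ be holomorphic near $z_0\in\mathbb C^2\setminus\mathbb R^2$. Suppose that for some $\Phi_0\in\mathcal S$ the function $\Phi_0(1,z)-\Theta(z)$ has a nondegenerate critical point at $z_0$, with value $0$. For $\Phi$ near $\Phi_0$ it has a critical point $z(\Phi)$, and the critical value has differential $\delta\Phi\mapsto\delta\Phi(1,z(\Phi))$. So the forms with critical value $0$ make up a four-manifold in $\mathcal S$, whose inclusion is admissible.

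### Jacobi curves and the classification

A *ray* is a null geodesic $\gamma$ with a marked point $x=\gamma(0)$. The Jacobi fields orthogonal to $\gamma$, modulo tangential ones, form a four-dimensional symplectic space $(W,\omega)$. Those vanishing at $\gamma(s)$ form a Lagrangian plane $\Lambda(s)$. The *Jacobi curve* $s\mapsto\Lambda(s)$ lies in the Lagrangian Grassmannian $LG$, a quadric in $\mathbb P^4$. It is conformally invariant and encodes the Penrose limit along $\gamma$.

Let $d_0$ be the absolute constant fixed in Sections 4 and 6. Call a ray

- *algebraic* if the Taylor series of its Jacobi curve at $x$ lies on an algebraic curve of degree at most $d_0$;
- *planar* if that series lies in a hyperplane;
- *nondegenerate* if it is neither.

The first condition says that any three linear forms in the Plücker coordinates satisfy a homogeneous relation of degree $d_0$. So the first two conditions are linear dependence conditions on Taylor series, and both are closed.

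**Theorem B.** *Near a point carrying a nondegenerate ray, the conformal class of the metric of $P_\Phi$ determines $\Phi$ up to sign and the action of $Sp(6,\mathbb R)$ on the Lagrangian graphs of the forms $\Phi_x$.*

*Nondegenerate rays exist in (b) for generic $A$, and in (c) for a nonempty open set of $\Theta$. The resulting operators are equivalent neither to self-adjoint operators nor to those of [CzM]. Modulo a finite-dimensional group, they depend on five functions of one real variable in (b), and on one holomorphic function of two complex variables in (c).*

Let $M_*$ be the open set of points that carry at least one non-algebraic ray. If $M$ is connected and $g$ is analytic, one such ray makes $M_*$ dense.

**Theorem C.** *Let $P$ be a Huygens operator. Every point of an open dense subset of $M_*$ has a neighbourhood on which one of the following holds:*

1. *$P$ or its adjoint is equivalent to $P_\Phi$ for an admissible $\Phi$;*
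2. *$g$ is of Petrov type D.*

**Theorem D.** *A formally self-adjoint Huygens operator is locally equivalent, on an open dense subset of $M_*$, to the wave operator of a plane wave.*

These theorems leave open the case in which *every* ray is algebraic, so the Carminati–McLenaghan conjecture is not proved in full. Any counterexample must have all its Penrose limits in one fixed finite-dimensional family of conformal classes.

**Method.** Earlier work uses the first few Taylor coefficients of the tail. We write its vanishing along one ray as a polynomial identity in two points. The identity persists on an algebraic envelope of the ray, which contains conjugate pairs even though the ray does not. Its poles at those pairs give linear conditions.

The use of quadratic phases generalizes Ward's formula for plane waves [Wa]; see also [HS]. The contact geometry of null geodesics is standard. Lemma 7 is a form of the flatness criterion for contact projective structures [Fo], and we prove it directly.

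## 2. Huygens' principle along one ray

Let $\Gamma$ be the squared geodesic distance from a point $y$, and let $U=V^0_y$ be the leading Hadamard coefficient, with $U(y)=1$. We use three classical facts [Fr, G2]:

- away from $y$, $P(U\delta(\Gamma))=(PU)\delta(\Gamma)$;
- $P$ is Huygens if and only if $PU=0$ on $\{\Gamma=0\}$ for every $y$;
- $P$ is Huygens if and only if its adjoint $P^*$ is.

A *complete integral* is a function $\varphi(x,z)$, $z\in\mathbb R^2$, such that $d\varphi$ is null and $z\mapsto[d\varphi]$ is a local diffeomorphism to the sphere of null directions. Here $d$ and $\nabla$ refer to $x$, and subscripts denote $z$-derivatives. Complete integrals exist near every ray by Hamilton–Jacobi theory.

The matrix $h_{ij}=g(d\varphi_i,d\varphi_j)$ is positive definite. Let a dot denote the derivative along $\nabla\varphi$. Differentiating $g(d\varphi,d\varphi)=0$ in $z$ gives
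$$\dot\varphi=\dot\varphi_i=0,\qquad \dot\varphi_{ij}=-h_{ij}.$$
Thus $(z,v,p)=(z,\varphi,\varphi_z)$ are coordinates on the local space $N$ of null geodesics. The contact form $\vartheta=dv-p\cdot dz$ pulls back to $d\varphi$. Its kernel is $W$, with coordinates $(\delta z,\delta p)$ and $\omega=dz_i\wedge dp_i$. The geodesics through $x$ form a surface in $N$, the *sky* of $x$. Its tangent plane is $\Lambda=\{(e,Be)\}$, where $B=\varphi_{zz}$.

For a solution $S$ of the eikonal equation, put $\mathcal T_Sa=2g(dS,da)+(\Box S+VS)a$. Choose $a(x,z)>0$ and $a_1(x,z)$ with
$$\mathcal T_\varphi a=0,\qquad\mathcal T_\varphi a_1=-Pa,$$
and set $\tilde a=\sqrt{\det h}/a$. The form $d\varphi\wedge d\varphi_1\wedge d\varphi_2=\pm\sqrt{\det h}\;\iota_{\nabla\varphi}\mathrm{vol}$ is closed, so $\tilde a$ solves the transport equation of $P^*$. Define
$$T=\varphi_{zzz},\quad F=\varphi_{zzzz},\quad \alpha=\frac{a_z}a,\quad\beta=\frac{a_{zz}}a,\quad\tilde\alpha=\frac{\tilde a_z}{\tilde a},\quad\tilde\beta=\frac{\tilde a_{zz}}{\tilde a},\quad b=-\frac{a_1}a.$$

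Let $\gamma$ be an integral curve of $\nabla\varphi$. Evaluate unprimed quantities at $\gamma(s)$ and primed ones at $\gamma(t)$. Put $G=(B-B')^{-1}$, $\mathsf T=T-T'$, $\mathsf F=F-F'$ and
$$\begin{aligned}K_0={}&\tfrac12G^{ij}(\beta_{ij}+2\alpha_i\tilde\alpha'_j+\tilde\beta'_{ij})-\tfrac12G^{ij}G^{kl}\mathsf T_{ijk}(\alpha_l+\tilde\alpha'_l)-\tfrac18G^{ij}G^{kl}\mathsf F_{ijkl}\\&+\mathsf T_{ijk}\mathsf T_{lmn}\left(\tfrac18G^{ij}G^{kl}G^{mn}+\tfrac1{12}G^{il}G^{jm}G^{kn}\right).\end{aligned}$$
Since $\dot B$ is definite, $\Delta=\det(B-B')$ is $(s-t)^2$ times a positive smooth function.

**Lemma 1.** *For $y=\gamma(t)$, $PU$ vanishes along $\gamma$ if and only if $K_0+b$ is independent of $s$.*

*Proof.* For $x$ near $\gamma(s)$, $s\ne t$, apply stationary phase, with a cutoff in $z$, to
$$I=\int e^{ik(\varphi(x,z)-\varphi(y,z))}\Big(a+\frac{a_1}{ik}\Big)(x,z)\,\tilde a(y,z)\,dz.$$
Up to a constant, $I=k^{-1}e^{ikS}(U_0+U_1/(ik)+\cdots)$. The critical value $S$ satisfies $dS=d\varphi$ and vanishes on the light cone of $y$. The first two terms of the standard expansion are
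$$U_0=a\tilde a'\Delta^{-1/2},\qquad U_1=-(K_0+b)U_0.$$
By the choice of $a$ and $a_1$, $PI=O(k^{-2})$. Hence $\mathcal T_SU_0=0$ and $\mathcal T_SU_1=-PU_0$.

Write $2U\delta(\Gamma)=\hat U\delta(S)$. On each generator of the cone, $U_0$ and $\hat U$ solve the same transport equation. Both are asymptotic to $|s-t|^{-1}$ at $y$, because $d\Gamma=\pm2(s-t)dS$. So they agree on the cone, and $2(PU)\delta(\Gamma)=(PU_0)\delta(S)$.

Thus $PU=0$ along $\gamma$ exactly when $U_1/U_0$ is constant on each side of $t$. The two constants then agree, since $\Delta^3(K_0+b)$ is smooth. ∎

If $P$ is Huygens, there is therefore a smooth function $\tilde b(t)$ with
$$K:=K_0+b+\tilde b'=0. \tag{2}$$

The next lemma passes from Taylor series to smooth objects.

**Lemma 2.** *Let $f_1,\dots,f_m$ be smooth vector-valued functions on an open set of rays. Suppose that at each ray the linear relations among their Taylor series along $\gamma$ form a line. Then this line depends smoothly on the ray, and locally only on $\gamma$.*

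*Proof.* Locally the line is the kernel of a finite matrix of derivatives of constant rank. So it has a smooth generator $(c_i)$. Differentiating $\sum c_if_i^{(k)}=0$ along $\gamma$ gives $\sum\dot c_if_i^{(k)}=0$ for all $k$. Hence $\dot c$ is proportional to $c$. ∎

## 3. Proof of Theorem A

At a given point, choose real linear coordinates with $p=(0,1,i)$. Then for some coframe $\chi$,
$$d\Phi(q)=q_0^2\chi_0+2q_0q_1\chi_1+2q_0q_2\chi_2+(q_1^2+q_2^2)\chi_3.$$
Give the covector $\sum\xi_a\chi_a$ the square $\xi_1^2+\xi_2^2-4\xi_0\xi_3$. Up to a factor, this is the only metric for which all $d\Phi(q)$ are null. Real $q$ give all null directions. Let $l_x$ denote a nonzero real linear form vanishing at $p(x)$; in these coordinates it is a multiple of $q_0$.

**The operator.** Polarize $\Phi$ and differentiate $d\Phi(p,p)=0$:
$$(\nabla d\Phi)(p,p)=-2\,d\Phi(p,\nabla p). \tag{3}$$
The covectors $d\Phi(p,w)$ span the totally null plane $\mathcal P=\langle\chi_3,\chi_1+i\chi_2\rangle$. The tensor (3) is symmetric and has one factor in $\mathcal P$. So it lies in $\mathcal P\otimes\mathcal P$ and is trace-free.

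Thus the real form $\Box\Phi$ vanishes at $p$, and equals $d\Phi(V_0)$ for a unique vector field $V_0$. The operator $P_\Phi=\Box-V_0$ annihilates every $f(\Phi(q))$. Conversely, the coefficients of $f''$, $f'$ and $f$ in this requirement determine the operator up to a factor.

**The complete integral.** The square of the covector $2\,d\Phi(q,\delta q)$ is $4\sum_{i=1}^2(q_0\delta q_i-q_i\delta q_0)^2$. The associated area form is $4q_0\,\iota_q(dq_0\wedge dq_1\wedge dq_2)$. So in any linear coordinates, $\varphi=\Phi_x(1,z)$ is a complete integral wherever $l_x(1,z)\neq0$. With a suitable normalization of $l_x$,
$$\sqrt{\det h}=|l_x(1,z)|. \tag{4}$$

Fix $y$ and $q$ with $l_y(q)\ne0$, and let $\gamma$ be the integral curve of $\nabla\Phi(q)$ through $y$. We claim that $l(q)\ne0$ on all of $\gamma$.

Let $X$ be the vector field metrically dual to $\chi_3$. It is annihilated by $\mathcal P$, so (3) gives $d\Phi(p,\nabla_Xp)=0$. Hence $\nabla_Xp$ is proportional to $p$, and $\ker l$ is constant along integral curves of $X$. If $l(q)=0$ at one point of such a curve, then $l(q)=0$ and $\nabla\Phi(q)$ is parallel to $X$ along the whole curve. By uniqueness of integral curves, $\gamma$ cannot meet it. This proves the claim.

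**The tail.** Choose coordinates with $l_y=q_0$. We may take $a=1$ and $a_1=0$. By (4), $\tilde a(y,z)$ is independent of $z$. Also $T=F=0$, since $\varphi$ is quadratic in $z$. Hence $K_0+b=0$.

By Lemma 1, $P_\Phi U=0$ on every null geodesic through $y$, except possibly the one tangent to $X$. By continuity it vanishes there too. ∎

## 4. Solving the functional equation

Let $P$ be Huygens and fix a non-algebraic ray. In this section all spaces are complexified, and "general" means outside a proper algebraic subset. We also view Lagrangian planes as lines in $\mathbb P(W)=\mathbb P^3$.

The Taylor series of
$$j=(B,T,F,\alpha,\beta,b,\tilde\alpha,\tilde\beta,\tilde b)$$
is a formal curve in $\mathbb C^{24}$. Take the common zero set of all polynomials of degree at most $7$ that vanish on it. Since $\mathbb C[[s]]$ is a domain, some irreducible component $\mathcal V$ of this set contains the formal curve. By Bézout's inequality, $\deg\mathcal V\le7^{24}$.

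The expression $\Delta^3K$ is a polynomial of degree at most $7$ in $(j,j')$. Applying the definition of $\mathcal V$ in each variable in turn, (2) gives
$$\Delta^3K=0\quad\text{on }\mathcal V\times\mathcal V. \tag{5}$$

For $j\in\mathcal V$ let $\Lambda_j$ be the graph of $B$, and let $Y\subset LG$ be the closure of the set of these planes. If $Y$ were a curve, its degree would be at most $2\cdot7^{24}$. We take $d_0\ge2\cdot7^{24}$, so $\dim Y\ge2$. We regard $T,\alpha,\dots$ as polynomials on $\Lambda_j$; for example, $T(w)=T(e,e,e)$ for $w=(e,Be)$.

**Lemma 3.** *If $j,j'\in\mathcal V$ and $\Lambda_j\cap\Lambda_{j'}=\mathbb Cw$, then $T(w)=T'(w)$.*

*Proof.* Here $\Delta=0$, and the adjugate of $B-B'$ is a nonzero multiple of $e\otimes e$. So (5) reduces to $\frac5{24}\mathsf T(e,e,e)^2=0$. ∎

Geometrically, Lemma 3 says that a tail-free wave cannot have a fold caustic.

For the rest of this section assume that the ray is nondegenerate. Then $Y$ is $LG$, or a surface cut out on $LG$ by a hypersurface of degree at least $2$. The Lagrangians containing a given vector form a line in $LG$, and the symplectic group permutes these lines transitively. Kleiman's transversality theorem gives:

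$(*)$ *A general $w\in W$ lies in at least two distinct general members of $Y$.*

In particular, a polynomial on $W$ of degree at most $7$ that vanishes on the planes $\Lambda(s)$, as a Taylor series in $s$, is zero.

**Lemma 4.** *Let $C$ be a homogeneous rational function of degree $d$ on $W$. Suppose it is polynomial on the general member of $Y$, but not polynomial on $W$. Then there is a vector $n$ such that:*

1. *$Y$ consists of the Lagrangian lines meeting an irreducible curve $\Sigma\subset\mathbb P(n^\perp)$ of degree $k\geq2$;*
2. *$C=H/r^m$, where $r=\omega(n,\cdot)$, $m\ge1$, and $H$ is a polynomial not divisible by $r$;*
3. *$km\le m+d$.*

*For general $e\in\Sigma$, expand $C(xe+y)=\sum_ic_i(y)x^{d-i}$ on $e^\perp$, with $y$ in a complement of $e$. If $c_0$ and $c_1$ are polynomials, then $k(m+2)\le m+d$.*

*Proof.* Let $\Pi$ be a component of the polar surface of $C$. The general line of $Y$ meets $\Pi$, and can do so only in the indeterminacy locus of $C$, which is a curve. Hence all lines of $Y$ meet an irreducible curve $\Sigma$. The Lagrangian lines meeting $\Sigma$ form an irreducible surface, which must be $Y$. Since $Y$ is not a hyperplane section, $\Sigma$ is not a line.

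For general $e\in\Sigma$, no component of $\Pi\cap e^\perp$ lies in the indeterminacy locus, because $\Sigma^\perp$ is at most a point. The general line through $e$ in $e^\perp$ is a general member of $Y$. It follows that $\Pi\cap e^\perp$ is a union of Lagrangian lines through $e$. Let $L_e$ be one of them. These lines sweep out $\Pi$.

For another general $e'\in\Sigma$, the point $L_e\cap e'^\perp$ lies on a second Lagrangian line in $\Pi$, through $e'$. If this point moved with $e'$, a general point of $\Pi$ would lie on two Lagrangian lines in $\Pi$. Then $\Pi$ would be tangent to the contact distribution of $\mathbb P^3$, which is impossible.

So it is a fixed point $n$, and $\Sigma\subset n^\perp$. This condition determines $n$. Moreover $L_e$ joins $n$ to $e$, so $\Pi=\mathbb P(n^\perp)$. This proves 1 and 2.

Choose the complement of $e$ to contain $n$. Each $r^mc_i$ is a polynomial of degree $m+i$ in $y$. So on the line $L_e$, $H$ vanishes at $e$ to order at least $m$. If $c_0$ and $c_1$ are polynomials, the terms $i=0,1$ vanish on $L_e$, and the order is at least $m+2$.

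The line $L_e$ is transverse to $\Sigma$ at a general $e$, since $\Sigma$ is not a line. So the nonzero form $H|_\Pi$, of degree $m+d$, is divisible by the corresponding power of the equation of $\Sigma$. ∎

**Proposition 5.** *There is a unique cubic form $C$ on $W$ with $T=C|_{\Lambda}$ on $\mathcal V$. It is real.*

*Proof.* By Lemma 3 and $(*)$, for general $w$ the value $T(w)$ is the same for all $j$ with $w\in\Lambda_j$. The variety of such pairs $(j,w)$ is irreducible. So this value is a rational function $C(w)$, homogeneous of degree $3$.

Suppose $C$ is not a polynomial, and apply Lemma 4. Lemma 3 shows that $c_0$ is constant. We show that $c_1$ is linear.

Take a local holomorphic section of $\mathcal V\to Y$ near a general point, and two distinct planes in its domain through the same $e\in\Sigma$. Identify $e$ with its $z$-component and complete it to a basis $(e,f)$ of $\mathbb C^2$. For nearby pairs of planes, adjust $e$ by a multiple of $f$ so that $B-B'=\operatorname{diag}(\varepsilon,\rho)$.

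At the chosen pair, $\varepsilon=0$ and $\rho\neq0$. Also $d\varepsilon\ne0$. Indeed, moving the point of $\Sigma$ on one of the planes changes $\varepsilon$ at the rate $\pm\omega(e,\delta e)$, and this is nonzero because $\Sigma$ is transverse to $L_e$.

Lemma 3 now gives $\mathsf T(e,e,e)=O(\varepsilon)$. Letting $\varepsilon\to0$ in $\varepsilon^2K=0$ yields
$$\mathsf F(e,e,e,e)=3\,\mathsf T(e,e,f)^2/\rho.$$
Parametrize the planes through $e$ by $\kappa=B(f,f)$. With $\tau=T(e,e,f)$ and $\phi=F(e,e,e,e)$, the identity reads
$$\phi(\kappa)-\phi(\kappa')=3\,\frac{(\tau(\kappa)-\tau(\kappa'))^2}{\kappa-\kappa'}.$$
At first order in $\kappa-\kappa'$ it gives $\phi_\kappa=3\tau_\kappa^2$. At third order it then gives $\tau_{\kappa\kappa}^2=0$. So $\tau$ is affine in $\kappa$, as is the vector $(f,Bf)$. Hence $c_1$ is linear.

Lemma 4 gives $2(m+2)\le m+3$, which is false. So $C$ is a polynomial. By $(*)$ it is determined by the real formal curve, and is therefore unique and real. ∎

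**Proposition 6.** *Suppose that $\varphi$ is quadratic in $z$ and $a\tilde a$ is affine in $z$. Then on $\mathcal V$, either $\alpha$ or $\tilde\alpha$ is the restriction of a fixed linear form on $W$.*

*Proof.* On $\mathcal V$ we have $T=F=0$ and $\beta+2\alpha\tilde\alpha+\tilde\beta=0$. So $\Delta K$ is a polynomial, and it vanishes on the irreducible variety $\mathcal V\times\mathcal V$.

*Step 1.* Represent $\Lambda$ by the Plücker bivector $f_1\wedge f_2$, where $f_i=(e_i,Be_i)$. Put
$$\alpha^\sharp=\alpha(f_1)f_2-\alpha(f_2)f_1,\qquad\Lambda[w]=\omega(w,f_1)f_2-\omega(w,f_2)f_1.$$
Let $\mathcal O$ be the coordinate ring of $\mathcal V$, and let $\mathcal L\subset\mathcal O$ be the span of the Plücker coordinates $1,B_{ij},\det B$.

We have $\Delta\,G(\alpha,\tilde\alpha')=-\omega(\alpha^\sharp,\tilde\alpha'^\sharp)$. All other terms of $\Delta K$ lie in $\mathcal O\otimes\mathcal L+\mathcal L\otimes\mathcal O$. So the classes of $\alpha^\sharp$ and $\tilde\alpha^\sharp$ in $W\otimes(\mathcal O/\mathcal L)$ span $\omega$-orthogonal subspaces of $W$. The orthogonal complement of the first is
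$$Z=\{w:\alpha(\Lambda[w])\in\mathcal L\}.$$
Defining $\tilde Z$ in the same way, we obtain $\dim Z+\dim\tilde Z\ge4$.

*Step 2.* By symmetry we may assume $\dim Z\geq2$. Then $\alpha$ is determined by $\Lambda$ for general $\Lambda\in Y$, since $\Lambda[w_1]$ and $\Lambda[w_2]$ are independent off a hyperplane section whenever $w_1,w_2$ are independent.

If $\Lambda_j\cap\Lambda_{j'}=\mathbb Cw$, then $\Delta K=0$ gives $(\beta+2\alpha\tilde\alpha'+\tilde\beta')(w)=0$. Adding the same equation with $j,j'$ exchanged gives
$$(\alpha-\alpha')(w)\,(\tilde\alpha-\tilde\alpha')(w)=0.$$
So for general $w$, if $\alpha(w)$ is not the same for all $j$ with $w\in\Lambda_j$, then $\tilde\alpha(w)$ is. Hence one of $\alpha,\tilde\alpha$ is the restriction of a rational function of degree $1$ on $W$.

We drop the assumption on $Z$ and call that one $\alpha$. If the rational function is linear, we are done. Otherwise Lemma 4 gives $\alpha=H/r$, with $H$ quadratic and $\Sigma=\{H=r=0\}$ a smooth conic.

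*Step 3.* We show that $Z=0$ in this case. Suppose $\alpha(\Lambda[w])=\ell(\Lambda)$, with $\ell$ linear and $w\ne0$.

First let $w$ be independent of $n$. Since $Y$ is the reduced zero divisor of $H(\Lambda[n])$, there is a constant $c$ such that on $LG$
$$H(\Lambda[w])-r(\Lambda[w])\ell(\Lambda)=c^2H(\Lambda[n]).$$
Take $\Lambda=e\wedge f$ with $e\in w^\perp\cap n^\perp$ and $H(e)\neq0$. Then $\omega(w,f)^2=c^2\omega(n,f)^2$ for all $f\in e^\perp$, so $e$ is proportional to $w\pm cn$. This is absurd, as there are infinitely many such points $[e]$.

Now let $w=n$. The hypothesis becomes $\ell(e\wedge f)=-2H(e,f)$ for all $e\in\Sigma$ and $f\in e^\perp$. Take distinct points $e,f\in\Sigma$ on a line through $n$; they satisfy $\omega(e,f)=0$. Exchanging them gives $H(e,f)=0$, which is impossible on a smooth conic.

*Step 4.* Therefore $\tilde Z=W$, so $\tilde\alpha^\sharp=\ell(\Lambda)$ for a linear map $\ell$ with values in $W$. For general $w$, the linear form $f\mapsto\omega(w,\ell(w\wedge f))$ on the plane $w^\perp/w$ vanishes on two lines, by $(*)$. So it is zero, and $\ell(\Lambda)\in\Lambda$ for every $\Lambda\in LG$.

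Thus $\tilde\alpha$ extends to a holomorphic section of $\Lambda^*$ over $LG$. Its value at $w$ is constant on the compact line of Lagrangians through $w$. That value is holomorphic on $W\setminus0$ and homogeneous of degree $1$, hence linear. ∎

## 5. Straightening the skies

Consider an open cone in symplectic $\mathbb R^6$, with Euler field $E$ and $\theta=\omega(E,\cdot)$. Call a connection *adapted* if it is torsion-free, symplectic and invariant under dilations, and satisfies $\nabla E=\mathrm{Id}$. Then $\nabla\theta=\omega$.

Adapted connections differ by homogeneous symmetric tensors $S(a,b,c)=\omega(S_ab,c)$ that vanish on $E$. The curvature $R(a,b,c,d)=\omega(R(a,b)c,d)$ is symmetric in $c,d$, and vanishes if any argument is $E$.

**Lemma 7.** *Let $\nabla$ be adapted. Suppose that $R(w,f,w,w)=0$ whenever $w,f\in E^\perp$ and $\omega(w,f)=0$. Then there is exactly one flat adapted connection $\nabla+S$ with $S|_{E^\perp}=0$.*

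*Proof.* Choose a homogeneous field $\nu$ with $\theta(\nu)=1$, and put $W=\{E,\nu\}^\perp$. The *order* of a component of $R$ is the number of its arguments equal to $\nu$, the others being in $W$. Write $c=w+t\nu$, and regard $\lambda=\omega(w,\cdot)$ as a one-form on the vector space $W$.

Add to $\nabla$ the tensor $S(c,c,c)=t^{m+1}f(w)$, with $f$ of degree $2-m$. For $a\in W$,
$$(\nabla_aS)(c,c,c)=(m+1)t^m\omega(a,w)f(w)+O(t^{m+1}),$$
and $\nabla_\nu S=O(t^{m+1})$. The terms quadratic in $S$ affect only curvature components of order at least $2m+2$. So components of order less than $m$ are unchanged, and at order $m$
$$\begin{aligned}\delta R(w,\cdot,w,w)&=\tfrac43f\lambda&&(m=0),\\ \delta R(\nu,\cdot,c,c)&=\tfrac{m(m+1)}3\,t^{m-1}f\lambda&&(m=1,2).\end{aligned} \tag{6}$$
Applying (6) to the lowest term of the difference of two flat connections proves uniqueness.

By hypothesis, $R(w,\cdot,w,w)$ is a quadratic multiple of $\lambda$, so (6) removes it. By polarization and the first Bianchi identity, all components of order $0$ then vanish.

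Suppose all components of order less than $m$ vanish, where $1\le m\le3$. Let $\sigma$ be the coefficient of $t^{m-1}$ in $R(\nu,\cdot,c,c)$. It is a one-form on $W$ with polynomial coefficients of degree $3-m$. By the first Bianchi identity, the coefficient of $t^{m-1}$ in $R(a,b,\nu,c)$ is $\frac12d\sigma(a,b)$, where $d$ is the exterior derivative on $W$. So $\sigma$ determines all components of order $m$.

For sections $e,a,b$ of $W$ we have $\theta(\nabla_ea)=-\omega(e,a)$. Hence the coefficient of $t^{m-1}$ in $(\nabla_eR)(a,b,c,c)$ is
$$\omega(e,a)\sigma(b)-\omega(e,b)\sigma(a)-\lambda(e)\,d\sigma(a,b).$$
Since $d\lambda=2\omega$, the second Bianchi identity says that $d(\lambda\wedge\sigma)=0$.

Wedging with $\lambda$ gives $\lambda\wedge\omega\wedge\sigma=0$, that is, $\sigma(w)=0$. So $\lambda\wedge\sigma$ is closed, homogeneous of positive degree, and annihilated by contraction with the Euler field of $W$. By Cartan's formula it is zero. Thus $\sigma=f\lambda$ with $f$ a polynomial of degree $2-m$. For $m\le2$ we remove it by (6). For $m=3$ it is already zero. ∎

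**Proposition 8.** *Let $P$ be Huygens. Near a point carrying a nondegenerate ray, there is an admissible $\Phi$ such that $P$ and $P_\Phi$ have the same null cones.*

*Proof.* Identify $\mathbb R_+\times N$ with an open cone in $\mathbb R^6$ by
$$q=q_0(1,z),\qquad\pi=q_0(2v-p\cdot z,\,p).$$
With $\omega=dq\wedge d\pi$ we have $\theta=2q_0^2\vartheta$ and $E^\perp/E=W$. The cone over the sky of $x$ is the Lagrangian graph $\pi=d_q(q_0^2\varphi)$. For the standard flat connection $\nabla^0$, its second fundamental form $\omega(\nabla^0_ab,c)$ at $q_0=1$ is $-T$.

By Proposition 5 and Lemma 2, $T=C|_\Lambda$ for a smooth field of cubics $C$ on $N$. Extend $C$ to a homogeneous symmetric tensor vanishing on $E$, and add it to $\nabla^0$. This gives an adapted connection for which all sky cones are totally geodesic.

Its curvature vanishes when all four arguments lie in $\Lambda(s)$. This is a condition of degree at most $4$ in $B$, so it holds on $Y$. By $(*)$, the linear form $R(w,\cdot,w,w)$ on $w^\perp/w$ is zero.

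Lemma 7 now gives a flat adapted connection. The sky cones are still totally geodesic, because they are tangent to $E^\perp$. In its affine coordinates, suitably centred, $\omega$ is constant and $E$ is the Euler field. The sky cones are open subsets of linear Lagrangian subspaces. Choose linear Darboux coordinates in which they are graphs $\pi=d_q\Phi_x$, with $\Phi_x\in\mathcal S$.

The old covector $q_0^2\,d\varphi$ and the new covector $d\Phi(q)$ agree at corresponding points, since both equal $\theta/2$ applied to the variation of the sky cone with $x$. So the covectors $d\Phi(q)$ are null and fill an open subset of the null cone.

Write covectors as Hermitian $2\times2$ matrices. Then $d\Phi(q)$ is a rank-one Hermitian matrix of quadratic forms, with nonconstant image. By unique factorization it equals $\pm o(q)o(q)^*$ for a real-linear map $o:\mathbb R^3\to\mathbb C^2$.

The map $o$ is injective, since the null cone has dimension $3$. Its image is a real hyperplane, so in suitable bases $o=(q_0,q_1+iq_2)$. Hence $d\Phi(T_xM)$ is spanned by $q_0^2$, $q_0q_1$, $q_0q_2$ and $q_1^2+q_2^2$, and $\Phi$ is admissible. ∎

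## 6. Proofs of Theorems C and D

Let $O\subset M_*$ be open and nonempty. It suffices to prove the conclusions on some nonempty open subset of $O$. Either some ray over $O$ is nondegenerate, or there is a nonempty open set of rays over $O$ that are planar and not algebraic.

### 6.1. The nondegenerate case

Take $\Phi$ from Proposition 8, and scale $P_\Phi$ so that
$$P=P_\Phi+V_1+c_1,\qquad P^*=P_\Phi+V_2+c_2.$$
Use the complete integral $\varphi=\Phi_x(1,z)$. By (4), Proposition 6 applies to an open set of rays.

Put $\eta=2\,d\log a+V_1^\flat$. The transport equation says that $g(\eta,d\varphi)=0$. So $\eta=\eta^0d\varphi+\eta^id\varphi_i$, and differentiation in $z$ gives $2\dot\alpha_i=\dot B_{ij}\eta^j$. Cartan's formula gives
$$\iota_{\nabla\varphi}dV_1^\flat=\dot\eta^0d\varphi+\dot\eta^id\varphi_i.$$

Suppose $\alpha$ comes from a linear form on $W$. Then $\alpha_i=k_i+B_{ij}k^j$ as Taylor series, with constant $k_i,k^j$. So $\dot\eta^j=0$, and $\nabla\varphi$ is an eigenvector of the skew endomorphism defined by $dV_1^\flat$. The same argument applies to $\tilde\alpha$ and $V_2$.

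A skew endomorphism with an open set of null eigendirections is zero. So at each point one of $dV_1^\flat,dV_2^\flat$ vanishes, and one of them vanishes on an open set. There, conjugation by a function turns $P$ or $P^*$ into $P_\Phi+c$.

The operators $P_\Phi+c$ and $P_\Phi$ are both Huygens and have the same coefficient $U$. Hence $cU=0$ on every light cone, and $c=0$. This proves Theorem C in this case.

Now suppose $P$ is formally self-adjoint. Then $P_\Phi^*=\mu^{-1}P_\Phi\mu$ for some function $\mu$. By (4), $l_x(1,z)$ solves the transport equation of $P_\Phi^*$. So $\mu(x)l_x(q)$ is constant along null geodesics. It defines a function $\hat l$ on an open cone in $\mathbb R^6$, homogeneous of degree $1$ and linear on every sky cone.

The Hessian of $\hat l$ annihilates $E$ and vanishes on each $\Lambda(s)$. By $(*)$ it vanishes on $E^\perp$, so it equals $\theta\otimes\zeta+\zeta\otimes\theta$ for some one-form $\zeta$. On $E^\perp$, the third derivative of $\hat l$ is then
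$$\omega(c,a)\zeta(b)+\omega(c,b)\zeta(a).$$
This is totally symmetric but has zero symmetrization, so $\zeta|_{E^\perp}=0$. The Hessian is therefore $\kappa\,\theta\otimes\theta$. For $b,c\in E^\perp$, the third derivative on $(c,b,\nu)$ is $\kappa\,\omega(c,b)$, which forces $\kappa=0$. So $\hat l$ is linear.

Choose the linear Darboux coordinates so that $\hat l=q_0$. Admissibility then says that the restriction of $\Phi_x$ to $\{q_0=0\}$ moves along a curve $L(u)$ with definite derivative. So $\Phi$ has the form (a). Repeating the first part of the argument with this $\Phi$ proves Theorem D in this case.

### 6.2. The planar case

The hyperplane containing the Jacobi curve is unique, since otherwise the curve would lie on a conic. By Lemma 2 it depends smoothly on $\gamma$ alone. Write its equation as $\omega(J\cdot,\cdot)|_\Lambda=0$, where $J\ne0$ is trace-free and $\omega(J\cdot,\cdot)$ is skew. Then $J$ preserves every $\Lambda(s)$.

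In a parallel orthonormal frame, write the Jacobi equation as $\ddot y=-\mathcal Ry$. Since $J$ preserves each $\Lambda(s)$, it acts by $y(s)\mapsto J_0(s)y(s)$. It maps solutions to solutions, so $\dot J_0=0$ and $[J_0,\mathcal R]=0$. The matrix $J_0$ is symmetric and trace-free.

Thus $W=W_1\oplus W_2$ is a sum of real symplectic planes. Each $\Lambda(s)$ meets $W_1$ in a line, which is a principal direction of the tidal matrix $\mathcal R$. Since $\dim Y\geq2$, $Y$ is the complexification of $\mathbb P(W_1)\times\mathbb P(W_2)$.

Choose a smooth frame $e_1,e_2$ of $W_1$ over $N$, and let $e=e_1+\tau e_2$ span $\Lambda\cap W_1$. As $\dot B$ is definite, $(\gamma,\tau)$ are local coordinates on the six-manifold of rays.

By Lemma 3, $T(e)$ is a rational function of $\tau$ on $\mathcal V$. Its degree is bounded in terms of $\deg\mathcal V$, hence by an absolute constant. Pass to the open set where this degree is maximal. By Lemma 2, $T(e)$ is there a rational function of $\tau$ with coefficients smooth in $\gamma$.

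Let $\mathbf e$ be the vector field on the manifold of rays that fixes $x$ and projects to $e$. Write $e=(e^z,e^p)$. Differentiating $e^p=Be^z$ along $\mathbf e$ and pairing with $e^z$ gives
$$\omega(e_1,e_2)\,\mathbf e(\tau)=T(e)+(\text{a cubic polynomial in }\tau).$$
So $\mathbf e$, and with it the four one-forms
$$\vartheta,\quad\mathcal L_{\mathbf e}\vartheta,\quad\mathcal L_{\mathbf e}^2\vartheta,\quad\mathcal L_{\mathbf e}^3\vartheta, \tag{7}$$
have coefficients rational in $\tau$ of absolutely bounded degree. These forms are the null covector $d\varphi\in T_x^*M$ and its first three derivatives along the integral curve of $\mathbf e$.

If the forms (7) were independent at some ray, their common kernel nearby would be the tangent plane to the sky. Then $\Lambda$ would be rational in $\tau$, of degree at most an absolute constant $d_1$. We fix $d_0=\max(d_1,2\cdot7^{24})$, which excludes this.

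So the forms (7) are dependent. The first three are independent, because $h$ is definite. Hence the integral curves of $\mathbf e$ are plane sections of the sphere of null directions, that is, circles.

The Weyl tensor cannot vanish on an open set here, since the Jacobi curves would then be conics. In a stereographic coordinate $\zeta$ on the sphere, the Weyl spinor is a polynomial $\psi(\zeta)$ of degree at most $4$. The trace-free tidal form is proportional to $\operatorname{Re}(\bar\psi\,d\zeta^2)$.

Where $\psi\neq0$, define a local coordinate $w$ by $d\zeta/dw=\sqrt\psi$. The principal directions are then horizontal and vertical, so $\zeta(w)$ maps one of these two families of lines to circles. A plane curve is a circle or line exactly when its Schwarzian derivative is real. So the Schwarzian of $\zeta(w)$ is real on an open set, and hence constant.

Therefore $\zeta$ is a Möbius function of $w$ or of $e^{\kappa w}$, and $d\zeta/dw$ is a polynomial of degree at most $2$ in $\zeta$. So $\psi$ is a perfect square, and the Petrov type is D or N.

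On a smaller open set the type is constant. In type N, the result (N) gives a plane wave. Type D is the second alternative of Theorem C, and (D) excludes it in the self-adjoint case. This completes the proofs of Theorems C and D. ∎

## 7. Proof of Theorem B

**Uniqueness.** Let $\Phi$ and $\Phi'$ define the same conformal class. Change the sign of $\Phi'$ if necessary, so that $d\Phi(q)$ and $d\Phi'(q)$ lie in the same half of the null cone. Nondegeneracy is open, so we can choose a nondegenerate ray different from the directions $X$ of both maps.

Near that ray, the map $(x,d\Phi(q))\mapsto(q,d_q\Phi_x)$ gives homogeneous Darboux coordinates on the space of null bicharacteristics. So does the corresponding map for $\Phi'$. The two resulting flat connections are adapted, and both make the sky cones totally geodesic. Their difference vanishes on every $\Lambda(s)$, hence on $E^\perp$ by $(*)$, and hence entirely by Lemma 7. So the change of coordinates is linear and symplectic.

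**Family (b).** Along the null geodesic with $q=(1,0,0)$, the quantities $k_a=L_{0a}+x_0x_a$ are constant. Its Jacobi curve is
$$\tfrac12B_{ij}=L_{ij}+\frac{(k_i-L_{0i})(k_j-L_{0j})}{k_0-L_{00}}.$$
Taking $L_{0i}=k_i=0$ gives an arbitrary curve with positive definite derivative, so nondegenerate rays occur. Nondegeneracy of a ray is witnessed by the nonvanishing of finitely many determinants in a finite jet. It therefore holds whenever a certain finite jet of $A$ lies outside a proper algebraic subset.

On a product of two surfaces the Jacobi equation decouples, so all rays are planar. Hence these operators are not equivalent to those of [CzM].

The two-form $dV^\flat$ is invariant under equivalence and vanishes for self-adjoint operators [G2]. The operator (1) is $\partial_u$ plus an operator symmetric for Lebesgue measure. So, modulo exact forms, $V^\flat$ is
$$(\partial_u)^\flat=-d\log\varrho+(\partial_u\log\varrho-\varrho^{-2})\,du,\qquad\varrho^2=x^TA^{-1}x.$$
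The two terms in the bracket are homogeneous in $x$ of degrees $0$ and $-2$. So this form is not closed, and (1) is never equivalent to a self-adjoint operator.

The hypersurfaces $u=\mathrm{const}$ are intrinsic to $\Phi$, being orthogonal to $X$. Along each of them, the vectors $(p,d_q\Phi_x(p))$ span the complexified graph of $L(u)$. So the operator determines the unparametrized curve $L$ in the six-dimensional Lagrangian Grassmannian, up to sign and $Sp(6,\mathbb R)$. This leaves five arbitrary functions.

**Family (c).** Take a generic analytic $A$, so that $(dA/du)(p)\ne0$, and choose coordinates with $p=(1,z_0)$. Solve $A(u)(1,z)=0$ for $u=u(z)$, and put $\Theta(z)=L(u(z))(1,z)$.

For $\Phi$ as in (b), the function $\Phi_x(1,z)-\Theta(z)$ has critical value $0$ at the point given by $p(x)$. Its Hessian there is
$$2\,\big(d_z(x\cdot(1,z))\big)^2+\frac{\big(d_zA(1,z)\big)^2}{(dA/du)(p)}.$$
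This is nondegenerate, because the line $x\cdot q=0$ is transverse to the conic $A(q)=0$. So this member of (b) belongs to (c).

Now add to $\Theta$ any small holomorphic function whose $1$-jet vanishes at $z_0$. The existence of a nondegenerate ray and the condition $dV^\flat\neq0$ both persist.

It remains to recover $\Theta$. Extend it to a function homogeneous of degree $2$. The vectors $(p,d_q\Phi_x(p))$ lie on the complex Lagrangian cone $\pi=d\Theta$. The complexified differential of $x\mapsto[p(x)]$ has rank $2$, because the critical point is nondegenerate and $d\Phi(p,\cdot)$ has rank $2$. So the complex lines through these vectors lie in no proper analytic subset of the cone, and they determine it. Thus the operator determines $\Theta$ up to sign, complex conjugation and $Sp(6,\mathbb R)$. ∎
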